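# Distinct distances on two lines: beyond the exponent 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two sets of $n$ points, lying on two lines that are neither parallel nor orthogonal, determine $\Omega(n^{3/2+c})$ distinct distances, where $c>0$ is an absolute constant. The best previous bound was $\Omega(n^{3/2})$, due to Solymosi and Zahl. We also improve their bound for sets of different sizes.

## 1. Introduction

Let $P_1,P_2$ be sets of $m\le n$ points on two lines in the plane that are neither parallel nor orthogonal. Let $D$ be the number of distinct distances between a point of $P_1$ and a point of $P_2$.

For $m=n$, Purdy conjectured that $D$ is superlinear, and Elekes and Rónyai [ER] proved this. Elekes [E] obtained $D=\Omega(n^{5/4})$ and gave an example with $D=O(n^2/\sqrt{\log n})$. Sharir, Sheffer and Solymosi [SSS] proved $D=\Omega(\min\{(mn)^{2/3},m^2\})$. The best previous bound, due to Solymosi and Zahl [SZ], is
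$$D=\Omega\big(\min\{(mn)^{3/4},\,m^2\}\big).\tag{1}$$
See [DS, P] for recent accounts. The first term is the smaller one when $m\ge n^{3/5}$. We improve both terms.

**Theorem 1.** For every $\eta>0$ there is $c>0$, depending only on $\eta$, such that
$$D\ge c\,(mn)^{3/4+c}\qquad\text{whenever } n^{3/5+\eta}\le m\le n .$$
In particular, for $m=n$ we have $D=\Omega(n^{3/2+c})$, with absolute constants.

**Theorem 2.** For all $m\le n$ we have $D=\Omega((mn)^{3/4})$, with an absolute constant.

Theorem 1 is the main result. Its proof is by contradiction and gives no numerical value of $c$. Theorem 2 has a short proof and is used along the way.

**Method and credit.** If (1) were nearly sharp, the constructions of [SSS] and [SZ] would give a point–hyperbola incidence graph that nearly attains the Szemerédi–Trotter bound (§3). In a large subgraph, the two ends of a random edge behave like independent vertices (§4). With the product formula, this forces a parameter attached to the edges to be constant up to factors of negligible height (§§5–6). A computation in $\mathrm{SL}_2$ then gives a contradiction (§7).

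The general scheme is that of OpenAI's power saving for unit distances [O]. That paper passes to a number field, proves an approximate independence statement, separates bounded from unbounded height, applies the product formula to adjacent edges, and finds an algebraic obstruction over the numbers of negligible height. Its theorem concerns unit circles and does not cover our hyperbolas, and we use no result from it. Theorem 2 uses the consecutive-elements idea of [RSSS], and our use of crossings follows Székely [Sz].

**Standard tools.**

* **Incidences** [PS]. Take $N$ points and $L$ lines or irreducible conics in $\mathbb R^2$. Suppose two curves share at most two points, and two of the points lie on at most two of the curves. Then there are $O((NL)^{2/3}+N+L)$ incidences.
* **Partitioning** [GK]. Given $N$ points in $\mathbb R^2$ and $d\ge1$, there is a nonzero polynomial of degree at most $d$ whose zero set cuts the plane into $O(d^2)$ open cells, each containing $O(N/d^2)$ of the points.
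* **Crossing lemma** [ACNS]. A drawing of a simple graph with $N$ vertices and $L\ge4N$ edges has $\Omega(L^3/N^2)$ crossings.
* **Heights** [BG, Ch. 1]. For a place $\nu$ of a number field $K$, let $|\cdot|_\nu$ extend the usual real or $p$-adic absolute value. We usually drop the subscript. Write
$$\int\phi=\sum_\nu \frac{[K_\nu:\mathbb Q_\nu]}{[K:\mathbb Q]}\,\phi(\nu).$$
Let $\iota$ be the indicator of the archimedean places, so $\int\iota=1$. The product formula says that $\int\log|z|=0$ for $z\ne0$. The height $h(z)=\int\log^+|z|$ therefore equals $\frac12\int\big|\log|z|\big|$ for $z\neq0$. We have $h(z^k)=|k|h(z)$, $h(zz')\le h(z)+h(z')$ and $h(z+z')\le h(z)+h(z')+\log2$. A root of a nonzero polynomial of degree at most two, with coefficients of height at most $R$, has height $O(R+1)$.

We write $X\ll Y$ for $X=O(Y)$, and $t_+=\max(t,0)$.

## 2. Coordinates, and proof of Theorem 2

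Represent each point by its signed distance from the intersection of the lines. This gives $A,B\subset\mathbb R$ with $D=|f(A,B)|$, where
$$f(a,b)=a^2+b^2-2sab,\qquad 0<|s|<1 .$$
Put $\sigma=1-s^2$.

Call $(A,B)$ *tidy* if $A,B\subset(0,\infty)$ and each of $a-sb$ and $b-sa$ is either always $\ge0$ or always $\le0$ on $A\times B$. In that case $f$ is strictly monotone in each variable on $A\times B$, in a direction independent of the other variable. Hence $b$ is a strictly monotone function of $a$ on each level set.

If $m\ge2$, we can make $(A,B)$ tidy while keeping a constant proportion of each set. First keep the more populated open half of each line, changing the sign of $s$ if necessary. Then compare the medians of $A$ and $sB$, and keep the upper half of the set with the larger median and the lower half of the other. Do the same for $B$ and $sA$.

**Proof of Theorem 2.** Since $D\ge n/2$, we may assume that $m$ exceeds a large constant. We may also assume that $(A,B)$ is tidy, with $|A|=m\le n=|B|$.

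For $a\in A$ and consecutive elements $b<b'$ of $B$, put
$$X=f(a,b)-f(a,b'),\quad Y=f(a,b)+f(a,b'),\quad P=(b-b')^2,\quad Q=b^2-b'^2 .$$
With $\tau=s^{-2}-1>0$, expansion gives
$$2PY=P^2+X^2+\tau(Q-X)^2 .$$
For fixed $(P,Q)$ this is a vertical parabola in the $(X,Y)$-plane, and the $n-1$ consecutive pairs give distinct parabolas. For fixed $(X,Y)$ it is a circle in the $(P,\sqrt\tau Q)$-plane with centre $(Y,\sqrt\tau X)$. So two points lie on at most two of the parabolas.

For each $a$, monotonicity shows that for at least half of the consecutive pairs, the ranks of $f(a,b)$ and $f(a,b')$ in $f(A,B)$ differ by at most $2D/(n-1)$. Such pairs of values give $O(D^2/n)$ points $(X,Y)$ in total. On each parabola, $X$ determines $a$. The incidence bound gives
$$m(n-1)/2\ll D^{4/3}+D^2/n+n .$$
Thus $D\gg\min\{(mn)^{3/4},m^{1/2}n\}=(mn)^{3/4}$. ∎

## 3. A nearly extremal graph

Suppose that Theorem 1 fails for some $\eta\le 2/5$. Then there is a sequence of configurations with
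$$n\to\infty,\qquad n^{3/5+\eta}\le m\le n,\qquad D\le(mn)^{3/4+o(1)} .$$
All objects below, including $s$, vary along this sequence, and we pass to subsequences freely. Implied constants do not vary along it. We write $X\lessapprox Y$ for $X\le n^{o(1)}Y$.

The real algebraic numbers form a real closed field. By Tarski's transfer principle we may take $s$ and all elements of $A,B$ to be real algebraic, preserving $0<|s|<1$, distinctness, and all equalities $f(a,b)=f(a',b')$. Let $K\subset\mathbb R$ be a number field containing them.

Make $(A,B)$ tidy, and then replace it by a pair of nonempty subsets minimizing $|f(A',B')|/(|A'||B'|)^{4/5}$. The minimum is $\lessapprox(mn)^{-1/20}$, and by Theorem 2 it is $\gg(|A'||B'|)^{-1/20}$. So after the replacement we still have $|A|\gtrapprox m$, $|B|\gtrapprox n$ and $D:=|f(A,B)|\lessapprox(mn)^{3/4}$. By minimality, subsets $A'\subset A$ and $B'\subset B$ of proportions $\alpha$ and $\beta$ satisfy
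$$|f(A',B')|\ge(\alpha\beta)^{4/5}D.\tag{2}$$

**Lemma 3.** After rescaling $A$ and $B$ by a common positive element of $K$, there are $H\ge1$, a finitely supported function $\rho\ge\iota$ on the places, and $S\subset A\times B$ with $|S|\gg|A||B|$, such that:

1. $h(s)\ll H$ and $\int\rho\ll H$.
2. Each coordinate $z$ of a point of $S$ satisfies $h(z)\ll H$ and
$$\int(\log|z|-M\rho)_+\ll M^{-1/10}H\quad\text{for all }M\ge1.\tag{3}$$
3. If $H\ge2$, then $h(a/b)\ge H/10$ for all $(a,b)\in S$.

*Proof.* Fix a small absolute constant $\delta>0$. Let $H-1$ be the infimum of those $R$ for which, for some positive $\kappa\in K$, a proportion at least $1-\delta$ of each of $A$ and $B$ satisfies $h(z/\kappa)\le R$. Rescale so that the sets $A_1,B_1$ of elements of height at most $H$ have proportion at least $1-\delta$.

Some level set of $f$ contains three points of $A_1\times B_1$. Since $f(a,b)$ and $ab$ determine $\{a,b\}$, two of these points have different products. Solving for $s$ gives $h(s)\ll H$.

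If $b\in B_1$ and $f(a,b)\in f(A_1,B_1)$, then $a$ solves a quadratic with coefficients of height $O(H)$. So $h(a)\le CH$ for an absolute $C$. Let $A_2=\{a\in A:h(a)\le CH\}$, and let $\alpha$ be the proportion of $A\setminus A_2$. The sets $f(A_1,B_1)$ and $f(A\setminus A_2,B_1)$ are disjoint, so (2) gives
$$(1-\delta)^{8/5}+(\alpha(1-\delta))^{4/5}\le1 .$$
Hence $\alpha\ll\delta^{5/4}$, and $\alpha\le\delta/4$ if $\delta$ is small. Define $B_2$ in the same way. Put
$$\rho=\mathbb E_{a\in A_2}\log^+|a|+\mathbb E_{b\in B_2}\log^+|b|+\log^+|s|+\iota .$$
Then part 1 holds.

Fix a place, $M\ge10$ and $r>M\rho$. The proportion $\alpha(r)$ of $a\in A_2$ with $\log|a|>r$ is at most $1/M$. At least half of the $b\in B_2$ have $\log|b|\le2\rho$. For such $a$ and $b$ the term $a^2$ dominates $f(a,b)$, and $\log|f(a,b)|>r$. By (2),
$$D^{-1}\,\#\{z\in f(A_2,B_2):\log|z|>r\}\gg\alpha(r)^{4/5}\ge M^{1/5}\alpha(r).$$
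Integrate over $r>M\rho$ and over the places. Every element of $f(A_2,B_2)$ has height $O(H)$, so
$$\mathbb E_{a\in A_2}\int(\log|a|-M\rho)_+\ll M^{-1/5}H .$$
Apply Markov's inequality for each $M=2^j$, $j\ge4$, and sum over $j$. With a large enough constant, (3) then holds for these $M$, and hence for all $M\ge1$, on a set $A_3\subset A_2$ of proportion at least $1-\delta/2$ in $A$. Obtain $B_3$ in the same way.

If $H<2$, take $S=A_3\times B_3$. Otherwise call a pair in $A_3\times B_3$ *far* if $h(a/b)\ge H/10$, and let $S$ be the set of far pairs. Suppose that their proportion is below $\delta/4$. Then some $b_0\in B_3$ is far from at most a proportion $\delta/4$ of $A_3$. Also, a proportion at least $1-\delta/2$ of the $b\in B_3$ are far from at most half of $A_3$. For each such $b$ some $a$ is far from neither $b$ nor $b_0$, so $h(b/b_0)\le H/5$. Taking $\kappa=b_0$ gives $H-1\le H/5$, a contradiction. ∎

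**The graph.** Order the points of $S$ along each level set of $f$. There are at least $|S|-D$ consecutive pairs $(a,b),(a',b')$. On one level set, the rank gaps in $A$ sum to at most $|A|$, and those in $B$ to at most $|B|$. So at least $|S|/2-D$ of these pairs have gap at most $4D|A|/|S|$ in $A$ and at most $4D|B|/|S|$ in $B$. For each of them, put an edge between
$$u=(u_1,u_2)=(a-a',\,a+a')\quad\text{and}\quad v=(v_1,v_2)=(b-b',\,b+b').$$
This gives a bipartite graph with sides $U,V$. Put
$$p=n^{5/4}m^{-3/4},\qquad q=m^{5/4}n^{-3/4},$$
so that $p\ge q\ge n^\eta$ and $p\ge n^{1/2}$. The graph has $\gtrapprox mn=p^2q^2$ edges, and
$$|U|\lessapprox mD/n\lessapprox pq^2,\qquad |V|\lessapprox nD/m\lessapprox p^2q .$$
All vertex coordinates are nonzero and have height $O(H)$. After doubling $\rho$, they satisfy (3).

Every edge satisfies
$$F(u,v):=u_1u_2+v_1v_2-s(u_1v_2+u_2v_1)=0,$$
or equivalently
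$$(v_1-su_1)(v_2-su_2)=-\sigma u_1u_2.\tag{4}$$
The equation is symmetric in $u$ and $v$. The curves $\gamma_v=\{u:F(u,v)=0\}$ are nondegenerate hyperbolas with axis-parallel asymptotes and distinct centres $sv$. So two of them meet in at most two points. By symmetry, two points of $U$ lie on at most two of them.

Call a subgraph *large* if it has $\gtrapprox p^2q^2$ edges. Call it *robust* if, in addition, its minimum degree is $\gtrapprox p$ on the $U$ side and $\gtrapprox q$ on the $V$ side. Every large subgraph, say with $L$ edges, contains a robust one: repeatedly delete vertices of degree below $L/(4|U|)$ or $L/(4|V|)$, according to the side.

Within a subgraph, $\mathbb E$ and $\mathbb P$ refer to a uniformly random edge $(u,v)$.

## 4. Mixing

All Hilbert spaces are real. Expanding the squared norm of a sum gives the following fact.

> $(*)$ Suppose $\lceil2/\epsilon^2\rceil$ vectors in the unit ball each have inner product at least $\epsilon$ with one vector in the unit ball. Then two of them have inner product at least $\epsilon^2/2$.

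**Lemma 4.** Let $G$ be robust and let $\chi$ map $V$ to the unit ball of a Hilbert space. Put $\mu(u)=\mathbb E[\chi(v)\mid u]$. Suppose that $\mathbb E\|\mu(u)\|^2\ge\epsilon$ for a fixed $\epsilon>0$. Then there is $z$ in the unit ball such that the edges of $G$ with $\langle\chi(v),z\rangle\ge\epsilon^4/512$ form a large subgraph. The same holds with the sides exchanged.

*Proof.* We do not use $p\ge q$, so the last sentence follows by symmetry. Let $U,V$ now be the sides of $G$, and let $L$ be its number of edges. Let $q_0$ be the smaller of $q$ and the minimum degree in $V$. Partition $U$ by a polynomial of degree at most $d=\lfloor q_0/\log n\rfloor$, with zero set $Z$. There are $O(q^2)$ cells, each with $\lessapprox p$ points, and $d|V|=o(L)$.

At most $d$ hyperbolas lie in $Z$, and they carry at most $|U|+d^2=o(L)$ edges. Every other hyperbola meets $Z$ in at most $2d$ points and is cut into $O(d)$ open *arcs*, each inside a cell. A *link* is the part of an arc between two consecutive points of $U$ on it. Call an edge $(u,v)$ *bad* if $u$ is not an endpoint of a link on $\gamma_v$. Each arc accounts for at most one bad edge, so there are $o(L)$ bad edges.

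*Step 1: correlation inside cells.* We have $\mathbb E\langle\mu(u),\chi(v)\rangle\ge\epsilon$. So at least $\epsilon L/2$ edges satisfy $\langle\mu(u),\chi(v)\rangle\ge\epsilon/2$. From these, discard the bad edges, and all edges at points $u$ where the proportion of bad edges exceeds $\epsilon^2/32$. Group the remaining edges on each arc into blocks of size $\lceil8/\epsilon^2\rceil$, discarding remainders. In total $o(L)$ edges are discarded.

By $(*)$, each block gives two points $u,u'$ in one cell with $\langle\mu(u),\mu(u')\rangle\ge\epsilon^2/8$. A given pair arises at most twice. So there are $\gtrapprox p^2q^2$ such pairs, and $\gtrapprox q^2$ cells contain $\gtrapprox p^2$ pairs each.

In such a cell, some point $u_0$ has $\gtrapprox p$ partners $u$. At each partner, a proportion at least $\epsilon^2/16$ of the edges satisfy
$$\langle\chi(v),\mu(u_0)\rangle\ge\epsilon^2/16,$$
and at least half of these edges are not bad. Hence the cell contains a family $\mathcal L$ of $\gtrapprox p^2$ links whose hyperbolas $\gamma_v$ satisfy this inequality. At most two links join a given pair of points, so $|\mathcal L|\lessapprox p^2$.

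*Step 2: from cells to the whole graph.* Say that two links *cross* if they share an interior point. By the crossing lemma, any $\gtrapprox p^2$ links of $\mathcal L$ contain $\gtrapprox p^4$ crossing pairs. So in any such subfamily, $\gtrapprox p^2$ links each cross $\gtrapprox p^2$ others. Choose one of them, restrict to the links that cross it, and repeat. For any fixed $k$, this produces $\gtrapprox p^{2k}$ ordered $k$-tuples of pairwise crossing links.

Take $k=\lceil512/\epsilon^4\rceil$. By $(*)$, each tuple contains two links whose hyperbolas satisfy $\langle\chi(v),\chi(v')\rangle\ge\epsilon^4/512$. A pair of links lies in $\lessapprox p^{2k-4}$ tuples, so the cell contains $\gtrapprox p^4$ such crossing pairs.

Two hyperbolas account for at most two crossing pairs in the whole plane. Summing over the cells gives $\gtrapprox p^4q^2$ pairs $v,v'$ with $\langle\chi(v),\chi(v')\rangle\ge\epsilon^4/512$. So some $v'$ has $\gtrapprox p^2q$ partners $v$, each of degree $\gtrapprox q$. Take $z=\chi(v')$. ∎

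**Proposition 5 (mixing).** Let $G$ be large, and let $\chi$ map its vertices to vectors of norm $O(1)$ in a Hilbert space. Along a subsequence, there are a robust $G'\subset G$ and vectors $z_U,z_V$ with the following property. In every robust subgraph of $G'$, and for every map $\phi$ from the vertices to vectors of norm $O(1)$,
$$\mathbb E\langle\phi(u),\chi(v)-z_V\rangle=o(1),\qquad \mathbb E\langle\phi(v),\chi(u)-z_U\rangle=o(1).$$
In particular, $\mathbb E\chi(v)=z_V+o(1)$ and $\mathbb E\chi(u)=z_U+o(1)$ in every such subgraph.

*Proof.* Give each edge the vector $\xi=(\chi(u),\chi(v))$. Let $R$ be the infimum of the constants $r$ such that, along some subsequence, the vectors of some large subgraph of $G$ lie in a ball of radius $r$. Diagonalizing and then deleting vertices of low degree, we obtain a subsequence and a robust $G'$ whose vectors lie within $R+o(1)$ of a centre $(z_U,z_V)$.

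Suppose that, along a further subsequence, $\mathbb E\|\mathbb E[\chi(v)-z_V\mid u]\|^2$ is bounded away from zero in a robust subgraph of $G'$. Apply Lemma 4 to a constant multiple of $\chi-z_V$. It gives a large subgraph, a fixed $\epsilon>0$ and a unit vector $z$ such that $\langle\xi-(z_U,z_V),z\rangle\ge\epsilon$ on all its edges. On these edges,
$$\|\xi-(z_U,z_V)-\epsilon z\|^2\le(R+o(1))^2-\epsilon^2,$$
contradicting the definition of $R$. So this expectation is $o(1)$, and the same holds on the other side. The Cauchy–Schwarz inequality finishes the proof. ∎

## 5. The height is unbounded

**Lemma 6.** $H\to\infty$.

*Proof.* Suppose $H=O(1)$ along a subsequence. For $z\ne0$, the archimedean places with $|\log|z||>t$ have measure at most $2h(z)/t$. So there are constants $R,\tau>0$ such that, for all $u\in U$ and $v\in V$:

* $|s|,|u_i|,|v_i|\le R$ for $i=1,2$, outside a set of archimedean places of measure at most $0.1$;
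* if $F(u,v)\ne0$, then $|F(u,v)|>\tau$ outside a set of archimedean places of measure at most $0.1$.

View each archimedean place as an embedding of $K$ in $\mathbb C$. Split the closed polydisc of radius $R$ in $\mathbb C^2$ into $O(1)$ pieces $Q$, so small that $F(u,\cdot)$ varies by at most $\tau$ on each piece whenever $|s|,|u_i|\le R$. In the $L^2$ space of pairs $(\nu,Q)$, define
$$\chi(v)=\mathbf 1[v\text{ lies in }Q\text{ at }\nu],\qquad \phi(u)=\mathbf 1[\,|F(u,\cdot)|\le\tau\text{ throughout }Q\text{ at }\nu\,].$$
The inner product $\langle\phi(u),\chi(v)\rangle$ lies in $[0,1]$. It is at least $0.9$ on edges, and at most $0.1$ when $F(u,v)\ne0$.

Pass to the subgraph given by Proposition 5, say with $L$ edges. Sample $u$ and $v$ *independently* from the two marginals of a random edge. The expected inner product is at least $0.9-o(1)$, so $\mathbb P(F(u,v)=0)\ge0.8-o(1)$.

On the other hand, each vertex has probability at most $\max(|U|,|V|)/L=o(1)$. Two distinct points of $U$ lie on at most two hyperbolas. So, with $u'$ an independent copy of $u$,
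$$\mathbb P(F(u,v)=0)^2\le\mathbb P\big(F(u,v)=F(u',v)=0\big)=o(1).$$
This is a contradiction. ∎

## 6. An almost constant edge parameter

By (4) and its symmetric form, $v_i\ne s^{\pm1}u_i$ on every edge. So the equation $F=0$ defines $T=T(u,v)\in K^*$ by
$$(u_1,v_1)=T\cdot(su_2-v_2,\ u_2-sv_2).\tag{5}$$

**Proposition 7.** Along a subsequence, $h(s)=o(H)$, and there are $T_0\in K^*$ and a robust subgraph on whose edges $h(T/T_0)=o(H)$ uniformly.

The proof occupies this section. The letters $M,k,l$ denote fixed positive integers. Constants in $O(\cdot)$ do not depend on them, but the rates in $o(\cdot)$ may. At each place put
$$x_i=\log|u_i|,\qquad y_i=\log|v_i|,\qquad \lambda=\big|\log|s|\big|+\big|\log|\sigma|\big|+\iota .$$
Then $\int\lambda\ll h(s)+1\ll H$.

### Step 1. Mixing for absolute values

For $z\in K^*$, define a function of a place $\nu$ and a real number $r$ by
$$\Lambda(z)(\nu,r)=\mathbf 1[r<\log|z|_\nu]-\mathbf 1[r<0].$$
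In $L^2$ we have $\|\Lambda(z)-\Lambda(z')\|^2=2h(z/z')$, and $\Lambda(1)=0$. Apply Proposition 5 to the map sending a vertex $(z_1,z_2)$ to $H^{-1/2}(\Lambda(z_1),\Lambda(z_2))$. Call the resulting graph $G_1$, and put
$$w=\lambda+\rho+\mathbb E_{G_1}\big(|x_1|+|x_2|+|y_1|+|y_2|\big),\qquad\text{so that }\int w\ll H .$$

We claim that in every robust subgraph of $G_1$, for each fixed real $t\geq1$,
$$\mathbb E\int\mathbf 1[|x_i|>tw]\,\min(|x_i|,|y_i|)\le O(H/t)+o(H),\tag{6}$$
and likewise with $x$ and $y$ exchanged. The left side is $\mathbb E\langle\phi(u),\Lambda(v_i)\rangle$, where
$$\phi(u)=\operatorname{sgn}(r)\,\mathbf 1[|r|<|x_i|]\,\mathbf 1[|x_i|>tw],\qquad \|\phi(u)\|^2\ll H .$$
By mixing, it equals $\langle\mathbb E\phi(u),\mathbb E_{G_1}\Lambda(v_i)\rangle+o(H)$. This inner product is at most
$$\int w\,\mathbb P(|x_i|>tw)\le t^{-1}\int\mathbb E|x_i|\ll H/t,$$
which proves (6).

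### Step 2. Mixing for closeness

For $z,z'\in K^*$, define at each place
$$\ell(z,z')=\log^+\frac{\max(|z|,|z'|)}{|z-z'|}=\log^+\frac1{|z/z'-1|}+O(\iota),$$
with $\ell(z,z)=\infty$. This function is symmetric and depends only on $z/z'$. The triangle inequality and the product formula give
$$\ell(z,z')\ge\min\{\ell(z,z''),\ell(z',z'')\}-O(\iota),\tag{7}$$
$$\int\ell(z,z')=h(z/z')+O(1)\qquad(z\ne z').\tag{8}$$

On an edge, for $\{i,j\}=\{1,2\}$, we have
$$\ell(v_i,su_i)=(y_j-x_j)_++O(\lambda),\qquad \ell(v_i,s^{-1}u_i)=(x_j-y_j)_++O(\lambda).\tag{9}$$
Indeed, (4) gives $|v_i/(su_i)-1|^{-1}=|s/\sigma|\cdot|v_j/u_j-s|$, which proves the first formula. The second follows by exchanging $u$ and $v$.

For each place and each $r>0$, define a kernel $k_{\nu,r}$ on $K^*$ as follows.

* At a non-archimedean place, it is the indicator of the equivalence relation $\ell(z,z')>r$.
* At an archimedean place, it is $\exp(-e^{2r}\|J(z)-J(z')\|^2)$, where $J(z)=(\log|z|,z/|z|)\in\mathbb R\times\mathbb C$ is computed in the corresponding embedding.

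These kernels are nonnegative and positive semidefinite, equal $1$ on the diagonal, and depend only on $z/z'$. Moreover,
$$\int_0^t k_{\nu,r}\,dr=\min(\ell,t)+O(\iota)\qquad(t\ge0).$$
In the archimedean case this follows from $\log^+(1/\|J(z)-J(z')\|)=\ell(z,z')+O(1)$.

For each $l\ge1$ there is therefore a map $\psi_l$ from $K^*$ to a Hilbert space, whose image has dense span, with
$$\langle\psi_l(z),\psi_l(z')\rangle=\int\!\int_{(l-1)w}^{lw}k_{\nu,r}(z,z')\,dr .$$
It satisfies $\|\psi_l(z)\|^2=\int w\ll H$. For $\Psi_M=\psi_1\oplus\dots\oplus\psi_M$ we have
$$\langle\Psi_M(z),\Psi_M(z')\rangle=\int\min\{\ell(z,z'),Mw\}+O(1).\tag{10}$$

Apply Proposition 5 to $G_1$ and the map
$$(z_1,z_2)\mapsto H^{-1/2}\bigoplus_{l\ge1}2^{-l}(\psi_l(z_1),\psi_l(z_2)).$$
From now on we work in the resulting robust graph $G_2\subset G_1$. In $G_2$, mixing holds with error $o(H)$ for $\Lambda$ and for every fixed $\Psi_M$, applied to either coordinate.

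### Step 3. The main inequality

Put $\Theta=\Lambda\oplus\Psi_M$ and $\Delta(z,z')=(\ell(z,z')-Mw)_+$. By (8) and (10), for $z\ne z'$,
$$\tfrac12\|\Theta(z)-\Theta(z')\|^2=M\int w+\int\Delta(z,z')+O(1).\tag{11}$$

Given a random edge $(u,v)$, let $v'\ne v$ be a uniformly random neighbour of $u$, and let $u'\ne u$ be a uniformly random neighbour of $v$. Then $(u,v')$ and $(u',v)$ are uniformly random edges. By (4), $v_i'\ne v_i$ and $u_i'\ne u_i$. We claim that, for $M$ above an absolute constant,
$$\mathbb E\int\big[\Delta(v_i,su_i)+\Delta(v_i,s^{-1}u_i)\big]\le\mathbb E\int\big[\Delta(v_i,v_i')+\Delta(u_i,u_i')\big]+O(H/M)+o(H).\tag{12}$$

Fix a place, let $j$ be the other index, and write $x=x_j$, $y=y_j$, $y'=\log|v_j'|$. By (9) and $\lambda\le w$, at most one of the two terms on the left is nonzero. If one is nonzero, say $\Delta(v_i,z)$ with $z=s^{\pm1}u_i$, then $\max(|x|,|y|)>Mw/3$.

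Suppose first that $|x|\ge|y|$. Applying (9) to the edges $(u,v)$ and $(u,v')$ gives
$$\ell(v_i,z)-\ell(v_i',z)\le\min\{2|x|,\ |y|+|y'|\}+O(w).$$
By (7), $\Delta(v_i,z)-\Delta(v_i,v_i')$ is therefore at most
$$\mathbf 1[|x|>Mw/3]\cdot\big(2\min(|x|,|y|)+2\min(|x|,|y'|)+O(w)\big).$$
The expected integral of this error is $O(H/M)+o(H)$, by (6) and the bound $w\mathbf 1[|x|>Mw/3]\le3|x|/M$. The case $|y|>|x|$ is symmetric and uses $\Delta(u_i,u_i')$. This proves (12).

Multiplication by $s$ induces an invertible isometry $\pi$ with $\Theta(sz)=\pi\Theta(z)$, acting separately on each summand. On the space of $\psi_l$ it is linear, because the kernel is invariant. On the space of $\Lambda$ it is the affine map
$$g(\nu,r)\mapsto g(\nu,r-\log|s|_\nu)+\Lambda(s)(\nu,r).$$

Put $\bar u=\mathbb E\Theta(u_i)$, $\bar v=\mathbb E\Theta(v_i)$ and
$$\Sigma=\mathbb E\|\Theta(u_i)-\bar u\|^2+\mathbb E\|\Theta(v_i)-\bar v\|^2 .$$
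Mixing makes the cross term negligible, so for each sign
$$\mathbb E\|\Theta(v_i)-\Theta(s^{\pm1}u_i)\|^2=\Sigma+\|\bar v-\pi^{\pm1}\bar u\|^2+o(H).$$
Expected conditional variance is at most variance, and the minimum degree tends to infinity. Hence
$$\mathbb E\|\Theta(v_i)-\Theta(v_i')\|^2+\mathbb E\|\Theta(u_i)-\Theta(u_i')\|^2\le2\Sigma+o(H).$$
Substitute (11) into (12) and use these two relations. The terms $M\int w$ and $\Sigma$ cancel, leaving
$$\|\bar v-\pi\bar u\|^2+\|\bar v-\pi^{-1}\bar u\|^2\le O(H/M)+o(H).$$
Thus $\|\pi^2\bar u-\bar u\|^2\le O(H/M)+o(H)$. Restrict to one summand and let $M$ be arbitrarily large. We obtain
$$\|\pi^2\,\mathbb E\theta(u_i)-\mathbb E\theta(u_i)\|=o(\sqrt H)\qquad\text{for each fixed }\theta\in\{\Lambda,\psi_1,\psi_2,\dots\}.\tag{13}$$

### Step 4. Consequences of almost invariance

Take $\theta=\Lambda$ in (13). The isometry $\pi^{2k}$ moves $\mathbb E\Lambda(u_i)$, a vector of norm $O(\sqrt H)$, by $o(\sqrt H)$. So it moves $0$ by at most $O(\sqrt H)+o(\sqrt H)$. But $\pi^{2k}0=\Lambda(s^{2k})$ has squared norm $4k\,h(s)$. Since $k$ is arbitrary,
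$$h(s)=o(H),\qquad\text{and hence }\int\lambda=o(H).\tag{14}$$

Now take $\theta=\psi_l$. By (13), $\mathbb E\psi_l(u_i)$ is within $o(\sqrt H)$ of
$$\mathbb E\,\frac1k\sum_{t=0}^{k-1}\psi_l(s^{2t}u_i).$$
The numbers $s^{2t}u_i$ are distinct, because $s$ is real with $0<|s|<1$. By (8), (10) and (14), distinct terms of this sum have inner product $o(H)$. So the displayed vector has squared norm at most $O(H/k)+o(H)$. Since $k$ is arbitrary, $\|\mathbb E\psi_l(u_i)\|=o(\sqrt H)$.

Mixing now gives $\mathbb E\langle\Psi_M(v_i),\Psi_M(s^{\pm1}u_i)\rangle=o(H)$. By (9), (10) and (14), for every fixed $M$ and $j=1,2$,
$$\mathbb E\int\min\{|x_j-y_j|,Mw\}=o(H).\tag{15}$$

### Step 5. Concentration of $T$

Let $\tilde x_j,\tilde y_j$ be the nearest points of $[-Mw,Mw]$ to $x_j,y_j$. Let $\Lambda_M$ be the restriction of $\Lambda$ to $|r|\le Mw$. By (15), applied with $2M$,
$$\mathbb E\|\Lambda_M(u_j)-\Lambda_M(v_j)\|^2=\mathbb E\int|\tilde x_j-\tilde y_j|=o(H).$$
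By mixing, the left side is at least the variance of $\Lambda_M(u_j)$, minus $o(H)$. So this variance is $o(H)$. If a star denotes an independent random edge, this says that $\mathbb E\int|\tilde x_j-\tilde x_j^*|=o(H)$.

Put $g_j=\max(x_j,y_j)$. Then
$$|g_j-\tilde x_j|\le|\tilde x_j-\tilde y_j|+(g_j-Mw)_++(-g_j-Mw)_+ .$$
The second term has integral $O(M^{-1/10}H)$, by (3) and $w\ge\rho$. The third is at most the integrand of (6) with $t=M$. Since $M$ is arbitrary,
$$\mathbb E\int|g_j-g_j^*|=o(H).$$

The linear map $(u_2,v_2)\mapsto(su_2-v_2,u_2-sv_2)$ has determinant $\sigma$. So (5) gives $\log|T|=g_1-g_2+O(\lambda)$. With (14), this yields $\mathbb E\,h(T/T^*)=o(H)$.

Fix a value $T_0$ of $T^*$ with $\mathbb E\,h(T/T_0)=o(H)$. On at least half of the edges, $h(T/T_0)$ is at most twice this mean. A robust subgraph of these edges proves Proposition 7. ∎

## 7. The contradiction

Work in the graph of Proposition 7, and fix a vertex $v^0$ on its $V$ side. Let $V_k$ be the set of vertices on that side within distance $2k$ of $v^0$, and let $U_k$ be the neighbourhood of $V_k$. The incidence bound and the minimum degrees give
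$$|U_k|\gtrapprox\min\{q^{3/2}|V_k|^{1/2},\ q|V_k|\},\qquad |V_{k+1}|\gtrapprox\min\{p^{3/2}|U_k|^{1/2},\ p|U_k|\}.$$
So if $|V_k|\gtrapprox p^\theta q$ with $0\le\theta\le2$, then $|U_k|\gtrapprox p^{\theta/2}q^2$ and $|V_{k+1}|\gtrapprox p^{1+\theta/2}q$. We start from $|V_1|\gtrapprox p\ge q$. Since $p^{5/3}q=n^{4/3}$ and $p\geq n^{1/2}$,
$$|V_4|\gtrapprox p^{7/4}q\ge n^{4/3+1/24}.\tag{16}$$

Call a number *small* if its height is $o(H)$, uniformly over the vertices involved. Since $H\to\infty$, smallness is preserved by boundedly many field operations, and by taking roots of nonzero polynomials of degree at most two.

Equation (5) can be rewritten as
$$\begin{pmatrix}v_1/T_0\\ v_2\end{pmatrix}=\begin{pmatrix}s&\sigma T/T_0\\ -T_0/T&s\end{pmatrix}\begin{pmatrix}u_1/T_0\\ u_2\end{pmatrix}.$$
This matrix has small entries and determinant $s^2+\sigma=1$. Write $(v^0_1/T_0,v^0_2)=\kappa(\zeta,1)$. Multiplying along a path, we choose for each $v\in V_4$ a matrix $N_v\in\mathrm{SL}_2(K)$ with small entries such that
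$$\binom{v_1/T_0}{v_2}=\kappa N_v\binom\zeta1 .$$
Since $v=(b-b',b+b')$ with $b,b'\in B$,
$$\frac{2b}\kappa=(T_0,1)\,N_v\binom\zeta1,\qquad \frac{2b'}\kappa=(-T_0,1)\,N_v\binom\zeta1.\tag{17}$$
Pass to a subsequence on which each of $T_0$ and $\zeta$ either is small or has height $\gg H$.

**Case 1: $T_0$ and $\zeta$ are small.** Take an edge $(u,v^0)$, coming from points $(a,b),(a',b')\in S$. By (17) and its analogue for $u$, both $b/\kappa$ and $a/\kappa$ are small. So $a/b$ is small, contradicting part 3 of Lemma 3.

**Case 2: $T_0$ is small and $\zeta$ is not.** The row vectors $\hat b=(T_0,1)N_v$ and $\hat b'=(-T_0,1)N_v$ in $\mathbb R^2$ have small entries. No nonzero row vector with small entries annihilates $\binom\zeta1$. So by (17), $b$ and $\hat b$ determine each other, as do $b'$ and $\hat b'$. Also
$$\det(\hat b,\hat b')=2T_0\ne0 .$$
Thus the vertices of $V_4$ give distinct incidences between at most $n$ points $\hat b'$ and at most $n$ distinct lines $\{z:\det(\hat b,z)=2T_0\}$. Hence $|V_4|\ll n^{4/3}$, contradicting (16).

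**Case 3: $T_0$ is not small.** By (16), three distinct vertices $v,v',v''\in V_4$ have the same $b$. Put $R=N_{v'}-N_v$ and $R'=N_{v''}-N_v$, and write $R=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}$. We have $(T_0,1)R\binom\zeta1=0$ by (17), and $R\binom\zeta1\ne0$ because $v'\ne v$. So $\alpha\zeta+\beta\ne0$ and
$$T_0=-\frac{\gamma\zeta+\delta}{\alpha\zeta+\beta}.$$
Since $T_0$ is not small, $\zeta$ is not small and $\det R\ne0$. The same reasoning applies to $R'$.

The two resulting Möbius transformations agree at $\zeta$. Clearing denominators gives a polynomial of degree at most two, with small coefficients, that vanishes at $\zeta$. It must vanish identically. So $R'=tR$ for some $t$, and $t\ne0,1$ because the three vertices are distinct. Now $\det(N_v+XR)-1$ is a quadratic in $X$ with leading coefficient $\det R\ne0$, yet it has the three roots $0,1,t$. This is impossible.

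Every case is contradictory, so the sequence assumed in §3 does not exist. This proves Theorem 1. ∎
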